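\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bn}{{\bf n}}
\newcommand{\del}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title{Self-bumping without wrapping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Bromberg and Holt that every
component of the interior of $AH(\pi_1(N))$ self-bumps when $N$ contains
a suitable essential annulus. If the core of the annulus is primitive, as
their argument requires, it is enough to follow the logarithm of one
cross ratio under a Dehn twist. A second argument, based on a computation
with three matrices, needs no primitivity. It also shows that
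$AH(\pi_1(N))$ is not locally connected.
\end{abstract}

\section{Introduction}

For a compact 3-manifold $N$, let $AH(\pi_1(N))$ be the space of
conjugacy classes of discrete, faithful representations of $\pi_1(N)$ in
$PSL_2(\C)$. Anderson and Canary \cite{AC} discovered that two components
of its interior can have intersecting closures. With McCullough
\cite{ACM}, they determined when this happens for $\del N$
incompressible. A single component $B$ {\em self-bumps} at
$\rho\in\overline B$ if $V\cap B$ is disconnected for all sufficiently
small neighborhoods $V$ of $\rho$ in $AH(\pi_1(N))$. Our aim is a short
proof of the main theorem of Bromberg and Holt \cite{BH}:

\medskip
\noindent{\bf Theorem \ref{main}.} {\em Suppose that the compact,
orientable, irreducible, atoroidal 3-manifold $N$ contains an essential,
boundary incompressible annulus, and that the core of this annulus cannot
be homotoped into a torus component of $\del N$. Then every component $B$
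of the interior of $AH(\pi_1(N))$ self-bumps at some point of
$\overline B$.}
\medskip

The boundary of $N$ may be compressible. McMullen \cite{McM} had treated
quasifuchsian space by means of projective structures. Bromberg and Holt
wrap $N$ around a drilled curve and distinguish two sequences in $B$ by
the homotopy classes of certain immersions. We know of no other proof in
their generality.

The hypotheses above are those of their preprint. Their argument also
assumes that the core is primitive (see the start of \cite[\S4]{BH}), and
the theorem is quoted with that assumption in \cite{Can,Mag}. We
therefore give two independent arguments. The first, in \S\ref{logs},
proves the primitive case and replaces theirs. The second, in
\S\S\ref{triangles}--\ref{bumping}, proves the theorem exactly as stated.
Like \cite{BH}, both use hyperbolization, Klein--Maskit combination and
Dehn filling. Neither uses immersions, deformations of metrics on compact
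manifolds, isotopies of short geodesics or biLipschitz estimates.

Here is the first argument for $N=S\times[0,1]$. Let $D$ be the Dehn
twist about a curve $c$. There is a cross ratio $F$ which tends to $1$
whenever $c$ becomes parabolic, and which $D$ multiplies by $e^\lambda$,
where $\lambda$ is the complex length of $c$. Since $B$ is a cell, $F$
has a logarithm on $B$. If there were no self-bumping, this logarithm
would extend continuously to the points of $\overline B$ where $c$ is
parabolic. Dehn filling gives sequences $\rho_n$ and $\rho_n'$ with a
common limit, both with $|\lambda|\sim2\pi/n$, such that $\rho_nD^{2n}$
and $\rho_n'D^n$ also have a common limit. Between the two limits the
logarithm would change both by $\pm4\pi i$ and by $\pm2\pi i$.

In the second argument we vary the shape of a rank two cusp, starting
from a discrete group. We arrange that the initial shape is enclosed by a
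curve of shapes, essentially a triangle, for which the group is
indiscrete or has torsion. After Dehn filling, this curve becomes a
sequence of small closed curves that the trace of one element cannot
cross.

Several ideas come from earlier work. The sequences are those of
Kerckhoff--Thurston \cite{KT} and Anderson--Canary \cite{AC}. Re-marking
them by Dehn twists is also from \cite{KT}; see Ito \cite{Ito}. The limit
of $(\log F)/2\pi i$ takes the place of the wrapping number in \cite{BH}.
The idea that a bounded component of a set of cusp shapes destroys local
connectivity is Bromberg's \cite{BrPT}, who applied it to punctured torus
groups. Magid \cite{Mag} extended this to closed surface groups,
separating representations by the complex length of the filled curve. Our
matrices are those of the Maskit embedding of the twice punctured torus
\cite{Ser}. We have not found the logarithm argument or the triangle in
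the literature.

\section{Preliminaries}\label{prelim}

Throughout, $N$ is compact, oriented, irreducible and atoroidal, with a
boundary component of genus at least two. (The annulus of Theorem
\ref{main} provides one.) We write $G=\pi_1(N)$ and
$$T_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
L_z=\begin{pmatrix}1&0\\z&1\end{pmatrix}.$$
{\em Kleinian} means discrete and torsion free. If $H$ is a maximal
abelian subgroup of a Kleinian group, every element outside $H$ moves the
fixed point set of $H$ off itself. In particular $H$ is malnormal. The
complex length $\lambda$ of an element is given, up to sign and
$2\pi i\Z$, by $\tr=\pm2\cosh(\lambda/2)$.

We use the following classical facts; see \cite[Chapter 7]{CM}. The set
$AH(G)$ is closed. Its interior, taken as usual among representations
that are parabolic on the boundary tori, is the set $MP(G)$ of
geometrically finite representations with no rank one cusps. Those
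induced by an orientation preserving homeomorphism from the interior of
$N$ to the quotient manifold form one component, which we call $B(N)$.
Every component is $B(N')$ for some $N'$ homotopy equivalent to $N$. If
$\del N$ is incompressible, every component is a cell.

Cut $N$ along essential disks until none remain. We call the resulting
components, other than balls, the {\em pieces} of $N$. Their fundamental
groups are the non-cyclic factors in the Grushko decomposition of $G$.
Hence homotopy equivalent manifolds have homotopy equivalent pieces.

\begin{lemma}\label{piece}
For a suitable choice of disks, the annulus $A$ of Theorem \ref{main} is
an essential annulus in a piece $N_0$. This piece has a boundary
component of genus at least two.
\end{lemma}

\begin{proof}
Since $A$ is incompressible and boundary incompressible, surgery along
innermost circles and outermost arcs turns any essential disk into one
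that misses $A$. After cutting, $A$ still has both properties, so we can
repeat. If $\del A$ met a torus in $\del N_0$, the core would lie in a
rank two abelian subgroup of $G$. It would then be homotopic into a torus
of $\del N$.
\end{proof}

A set $C=\{c_1,\dots,c_k\}$ of disjoint simple closed curves on $\del N$
is {\em pinchable} if the $c_j$ generate pairwise non-conjugate maximal
abelian subgroups of $G$. Form $N_C$ by attaching a copy of
$T^2\times[0,1]$ for each $j$, gluing an essential annulus in
$T^2\times\{0\}$ to a neighborhood of $c_j$. This is the same as pushing
$C$ into the interior and drilling it out. If $d_j$ is a curve on the
$j$-th torus crossing $c_j$ once, then
\begin{equation}\label{pres}
\pi_1(N_C)=\langle G,d_1,\dots,d_k\mid[c_j,d_j]=1\rangle .
\end{equation}

\begin{lemma}\label{drill}
If $C$ is pinchable, then $N_C$ is irreducible and atoroidal. For
suitable $d_j$, there are $\sigma,\sigma'\in B(N_C)$ that agree on $G$
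and satisfy $\sigma'(d_j)=\sigma(d_j)^2$.
\end{lemma}

\begin{proof}
This is the standard use of the second Klein--Maskit combination theorem
\cite{Mas}. Let $P$ consist of the boundary tori and annular
neighborhoods of the $c_j$. By malnormality $(N,P)$ is a pared manifold.
Thurston's hyperbolization theorem \cite{Mor} gives a geometrically
finite representation whose quotient, with its conformal boundary, is
$N-P$.

For each $j$, use coordinates in which $c_j$ acts as $T_1$. When $R$ is
large, the half-spaces over $\{\pm\operatorname{Im}z\ge R\}$, taken
modulo $T_1$, embed disjointly in the quotient. Remove their interiors
and glue the two exposed annuli by $T_{2iR}$. This replaces each rank one
cusp by a rank two cusp attached along the same annulus. The holonomy is
a point of $B(N_C)$ with $d_j$ acting as $T_{2iR}$. Use $R$ for $\sigma$
and $2R$ for $\sigma'$.
\end{proof}

Filling $N_C$ along the slopes $d_jc_j^{n_j}$ gives $N$ with solid tori
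attached along longitudinal annuli. So the inclusion of $N$ in the filled
manifold is homotopic to an orientation preserving homeomorphism. For
these slopes, Thurston's Dehn filling theorem \cite{Th}, in its
geometrically finite form \cite{BO,Com,BrDS}, reads as follows.

\begin{theorem}[Hyperbolic Dehn filling]\label{fill}
Let $\sigma\in B(N_C)$, and let $w_j\in\C-\R$ be such that
$(\sigma(c_j),\sigma(d_j))$ is conjugate to $(T_1,T_{w_j})$. For all
$\bn\in\Z^k$ with $\min|n_j|$ large, there are representations
$\sigma_\bn$ of $\pi_1(N_C)$ and numbers $w_{j,\bn}$ such that:
\begin{enumerate}
\item $\sigma_\bn(d_jc_j^{n_j})=1$ and $\sigma_\bn|_G\in B(N)$;
\item $\sigma_\bn(c_j)$ has complex length $2\pi i/(n_j+w_{j,\bn})$;
\item $\sigma_\bn\to\sigma$ and $w_{j,\bn}\to w_j$ as
$\min|n_j|\to\infty$.
\end{enumerate}
\end{theorem}

Item (2) is the filling equation $u+n_jv=2\pi i$ for the complex lengths
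$u$ and $v$ of $d_j$ and $c_j$, with $w_{j,\bn}=u/v$.

\section{Twists and logarithms}\label{logs}

A {\em primitive annulus} is an essential annulus in a piece of $N$ whose
core generates a maximal abelian subgroup of $G$. By Lemma \ref{piece},
the annulus of Theorem \ref{main} is primitive if its core is not a
proper power. The first lemma, which is also needed in \cite{BH}, serves
only to reduce to the component $B(N)$.

\begin{lemma}\label{invariance}
If $N$ contains a primitive annulus, so does every $N'$ homotopy
equivalent to $N$.
\end{lemma}

\begin{proof}
Passing to pieces, we may assume that the boundaries are incompressible.
By Johannson's theorem \cite{Joh}, there is a homotopy equivalence
$f:N\to N'$ that is a homotopy equivalence between the characteristic
submanifolds and a homeomorphism between the closures of their
complements. Isotope the annulus into a characteristic component $X$.

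If $\pi_1(X)$ is abelian, then $X$ is a solid torus and its frontier
annuli are primitive. So are their images. Otherwise $X$ and the
corresponding component $X'$ are $I$-bundles, and the annulus is
vertical. The map $f$ induces a boundary preserving homotopy equivalence
of the base surfaces, which is homotopic to a homeomorphism. Hence $X'$
contains a vertical annulus with the corresponding core.
\end{proof}

Let $A$ be a primitive annulus in the piece $N_0$, isotoped off the
cutting disks, and let $c$ be one of its boundary curves. Then $\{c\}$ is
pinchable. Let $D$ be the automorphism of $G$ induced by the Dehn twist
about $A$. It fixes $c$, and $D^n$ inserts $c^{\pm n}$ wherever a loop
crosses $A$. Since the twist is an orientation preserving homeomorphism,
the map $\rho\mapsto\rho D$ preserves $B=B(N)$.

\begin{lemma}\label{log}
There is a continuous function $\ell:B\to\C$ such that:
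\begin{enumerate}
\item $\lambda(\rho)=\ell(\rho D)-\ell(\rho)$ is a complex length of
$\rho(c)$ with positive real part;
\item $e^{\ell(\rho)}\to1$ as $\rho$ tends to any $\xi\in\overline B$
with $\xi(c)$ parabolic.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $a,b\in\pi_1(N_0)-\langle c\rangle$ with $D(a)=a$ and
$D(b)\in cb\langle c\rangle$. If $A$ separates $N_0$, take one from each
side, so that $D(b)=cbc^{-1}$. This is possible because $A$ is not
boundary parallel. Otherwise let $b$ cross $A$ once, with $D(b)=cb$, and
let $a=b^{-1}cb$.

For $\rho\in MP(\pi_1(N_0))$ the element $\rho(c)$ is loxodromic. Let
$p^-$ and $p^+$ be its repelling and attracting fixed points, and let
$\phi$ be a M\"obius map sending them to $0$ and $\infty$. The cross
ratio
$$F(\rho)=\frac{\phi(\rho(b)p^+)}{\phi(\rho(a)p^+)}$$
is finite and nonzero, because $a,b\notin\langle c\rangle$. The
components of $MP(\pi_1(N_0))$ are cells, so $F$ has a continuous
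logarithm.

Restriction maps $B$ into $MP(\pi_1(N_0))$. Indeed, finitely generated
subgroups of geometrically finite groups of infinite covolume are
geometrically finite \cite{Mor}, and an abelian subgroup that meets a
free factor nontrivially lies in it. Let $\ell$ be the pull-back of the
logarithm to $B$.

Passing from $\rho$ to $\rho D$ leaves $p^\pm$ and $\rho(a)p^+$ alone and
moves $\rho(b)p^+$ by $\rho(c)$. This multiplies $F$ by the expanding
multiplier of $\rho(c)$, which proves (1). For (2), assume that the fixed
point $p$ of $\xi(c)$ is finite, and take $\phi(z)=(z-p^-)/(z-p^+)$. As
$\rho\to\xi$ we have $p^\pm\to p$, so $\phi\to1$ locally uniformly away
from $p$. Since $\xi(a)p$ and $\xi(b)p$ differ from $p$, we get $F\to1$.
\end{proof}

\begin{theorem}\label{primitive}
If $N$ contains a primitive annulus, every component $B$ of $MP(G)$
self-bumps.
\end{theorem}

\begin{proof}
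By Lemma \ref{invariance} we may take $B=B(N)$. Suppose that $B$ does not
self-bump. Then each $\xi\in\overline B$ with $\xi(c)$ parabolic has a
neighborhood $V$ such that $V\cap B$ is connected and $|e^\ell-1|<1$ on
$V\cap B$. There $\ell$ differs from the principal logarithm of $e^\ell$
by a constant. So $\ell$ has a finite limit $\ell(\xi)$ at every such
point, and therefore so does $\lambda$.

The function $\lambda(\rho D)-\lambda(\rho)$ is continuous on $B$ with
values in $2\pi i\Z$, so it is a constant $\kappa$. Summing gives
$$\ell(\rho D^n)-\ell(\rho)=n\lambda(\rho)+\tbinom n2\kappa .$$

Take $\sigma$ and $\sigma'$ from Lemma \ref{drill} with $C=\{c\}$. Let
$\rho_n,\rho_n'\in B$ be the restrictions to $G$ of their fillings. Both
sequences tend to $\rho_\infty=\sigma|_G$. Also $\rho_n(c)^{2n}$ and
$\rho_n'(c)^n$ both tend to $\sigma(d)^{-2}$. Hence $\rho_nD^{2n}$ and
$\rho_n'D^n$ have a common limit $\xi\in\overline B$, and
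$\xi(c)=\rho_\infty(c)$ is parabolic. It follows that
$$2n\lambda(\rho_n)+\tbinom{2n}2\kappa\qquad\text{and}\qquad
n\lambda(\rho_n')+\tbinom n2\kappa$$
both converge to $\ell(\xi)-\ell(\rho_\infty)$.

Since $\lambda(\rho_n)$ and $\lambda(\rho_n')$ converge, $\kappa=0$ and
both tend to $0$. By Theorem \ref{fill}, each is then
$\pm2\pi i/(n+O(1))$. Thus $|\ell(\xi)-\ell(\rho_\infty)|$ equals both
$4\pi$ and $2\pi$, a contradiction.
\end{proof}

\section{Traces and triangles}\label{triangles}

We turn to the second argument, which uses nothing from \S\ref{logs}.
Assume only that some piece $N_0$ of $N$ has a boundary component $S$ of
genus at least two.

Let $\Sigma$ be the torus $\R^2/2\Z^2$ with small disks removed about
$(\frac12,\frac32)$ and $(\frac32,\frac12)$. Let $c_1,c_2$ be the
vertical circles through $(0,0)$ and $(1,1)$, and let $e_1,e_2$ be the
horizontal circles through the same points.

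\begin{lemma}\label{curves}
We can embed $\Sigma$ in $\del N$ so that $c_1$ and $c_2$, together with
one or two curves disjoint from $\Sigma$, form a pinchable set $C$, and
each component of $\del\Sigma$ is homotopic in $N$ to a curve of $C$.
\end{lemma}

\begin{proof}
Embed $\Sigma$ in $S$ with connected complement. Let $C$ consist of
$c_1$, $c_2$ and one curve outside $\Sigma$ from each isotopy class
represented by $\del\Sigma$. Move everything by a high power of a
pseudo-Anosov map $f$ of $S$. The curves of $C$ are then close to the
attracting lamination of $f$, and they cross any essential curve fixed in
advance \cite{FLP}.

If $C$ is not pinchable in $N_0$, then some $g\in\pi_1(N_0)-\pi_1(S)$
conjugates some $c_j$ to some $c_l^{\pm1}$, possibly with $j=l$. If
$N_0=S\times I$, there is no such $g$. If $N_0$ is a twisted $I$-bundle,
then the covering involution $\iota$ of $S$ takes $c_j$ to $c_l$ up to
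isotopy. We prevent this by choosing $f$ so that $\iota$ moves its
attracting lamination. Such $f$ exist because attracting laminations are
dense and $\iota$, being orientation reversing, moves some curve.

In all other cases, the characteristic submanifold of $N_0$ misses an
essential simple closed curve $\alpha\subset S$. The element $g$ gives an
essential singular annulus, which deforms into the characteristic
submanifold as a map of pairs \cite{Joh}. This is impossible, since $c_j$
crosses $\alpha$.

Finally, isotope $\Sigma\cup C$ off the cutting disks. As $\pi_1(N_0)$ is
a free factor of $G$, the set $C$ is pinchable in $N$.
\end{proof}

The boundary of $N_C$ contains a copy $\Sigma'$ of $\Sigma$, in which the
gluing annuli about $c_1$ and $c_2$ are replaced by their complements in
the attached tori. From now on $e_1$ and $e_2$ lie on $\Sigma'$. Put the
base point on $e_1$, at the left edge of the annulus about $c_1$. Let
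$a,b\in G$ be the upward loops around $c_1$ and $c_2$, the latter reached
by moving left along $e_1$. Let $t$ be $e_1$ traversed to the right, and
let $t_0\in G$ be the corresponding loop on $\Sigma$. The loops $t$ and
$t_0$ differ only in the two tori, so we can choose the generators in
(\ref{pres}) with
$$t=d_1t_0d_2,\qquad[a,d_1]=[b,d_2]=1 .$$
Put $b'=tbt^{-1}$. The boundary curves of $\Sigma'$ are represented by
$ab^{-1}$ and $a(b')^{-1}$. Sliding the two halves of $e_2$ across the
squares $[0,1]^2$ and $[1,2]^2$ shows that $e_2$ is represented by
$b'ta^{-1}=tba^{-1}$, and hence by $a^{-1}tb$.

\begin{lemma}\label{coords}
Every $\sigma\in AH(\pi_1(N_C))$ has a unique conjugate of the form
$$\sigma(a)=T_2,\qquad\sigma(b)=L_2,\qquad\sigma(t)=T_xL_y,$$
and $(x,y)$ depends continuously on $\sigma$. The traces of $e_1$ and
$e_2$ are $2+xy$ and $2+(x-2)(y+2)$.
\end{lemma}

\begin{proof}
The elements $a$, $b$, $ab^{-1}$ and $a(b')^{-1}$ lie in rank two abelian
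subgroups, so their images are parabolic. Since $C$ is pinchable, $a$
commutes with neither $b$ nor $b'=d_1(t_0bt_0^{-1})d_1^{-1}$.

Conjugate so that $\sigma(a)=T_2$ and $\sigma(b)=L_r$ with $r\ne0$. From
$\tr(T_2L_{-r})=2-2r=\pm2$ we get $r=2$. If $x$ is the fixed point of
$\sigma(b')$, the same computation gives $\sigma(b')=T_xL_2T_{-x}$. So
$T_{-x}\sigma(t)$ commutes with $L_2$ and equals some $L_y$. Each step is
unique and continuous. Finally, $\tr(T_xL_y)=2+xy$ and
$\sigma(a^{-1}tb)=T_{x-2}L_{y+2}$.
\end{proof}

\begin{lemma}\label{second}
The set $\{e_1,e_2\}$ is pinchable in $N_C$.
\end{lemma}

\begin{proof}
Each $e_j$ has exponent sum $1$ in both $d_1$ and $d_2$. So it is not a
proper power and is not homotopic into a boundary torus. It therefore
generates a maximal abelian subgroup. Now take any $\sigma\in B(N_C)$,
normalized as in Lemma \ref{coords}. Multiply $\sigma(d_1)$ by $T_{-x}$
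and $\sigma(d_2)$ by $L_{-y}$. By (\ref{pres}) the result is a
representation, and it kills $e_1$ but not $e_2$. Hence the two subgroups
are not conjugate.
\end{proof}

\begin{lemma}\label{triangle}
There are $\sigma\in B(N_C)$, with coordinates $(x,y)$, and a bounded
open set $\Delta\subset\C$ containing $x$, such that
$\Gamma_z=\langle T_2,L_2,T_zL_y\rangle$ is not Kleinian for any
$z\in\del\Delta$.
\end{lemma}

\begin{proof}
Put $p=-4/y$ and $q=2-4/(y+2)$. If $z$ lies on the open segment $(0,p)$
or $(2,q)$, then $T_zL_y$ or $T_{z-2}L_{y+2}$ has trace in $(-2,2)$, so
$\Gamma_z$ contains an elliptic element. We will make these two segments
cross just beyond $x$.

Apply Lemma \ref{drill} and Theorem \ref{fill} to $N_C$ and
$\{e_1,e_2\}$, with $\bn=(\epsilon_1n,\epsilon_2n)$ for signs
$\epsilon_j$ to be chosen. This gives a sequence in $B(N_C)$ converging
to a point of $AH(\pi_1(N_C))$ where $e_1$ and $e_2$ are parabolic. At
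the limit, $xy$ and $(x-2)(y+2)$ lie in $\{0,-4\}$. Neither is $0$, since
$t$ and $a^{-1}tb$ generate maximal abelian subgroups containing neither
$a$ nor $b$. Solving gives $y=x-2$ and $x=1\pm i\sqrt3$. So along the
sequence, the triangle with vertices $0,2,x$ tends to an equilateral one.

By Theorem \ref{fill}, along the sequence
$2+xy=-2\cos(\pi/(\epsilon_1n+w_{1,\bn}))$. Therefore
$$\frac xp=\cos^2\frac{\pi}{2(\epsilon_1n+w_{1,\bn})}
=\exp\left(-\frac{\pi^2}{4n^2}+\frac{\epsilon_1\pi^2w_1}{2n^3}
+o(n^{-3})\right).$$
The same formula holds for $(x-2)/(q-2)$, with $\epsilon_2$ and $w_2$.
Thus $[0,p]$ and $[2,q]$ are longer than $[0,x]$ and $[2,x]$ by amounts
comparable to $n^{-2}$. Since $w_j\notin\R$, they are turned away from
these segments through angles comparable to $n^{-3}$, in directions
determined by the $\epsilon_j$.

Choose the signs so that both base angles of the triangle increase. The
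rays along $[0,p]$ and $[2,q]$ then meet at a point $v$ with
$|v-x|=O(n^{-3})$, and $x$ is inside the triangle with vertices $0,2,v$.
For large $n$, the point $v$ lies on both open segments $(0,p)$ and
$(2,q)$. Fix such an $n$, and let $\sigma$ be that term of the sequence.

It remains to treat the base. The group $\Gamma_z$ contains the
parabolics $T_zL_2T_{-z}$ and $T_jL_2T_{-j}$ for $j=0,1,2$; note that
$T_1L_2T_{-1}=-T_2L_2^{-1}$. The product of $T_zL_2T_{-z}$ and
$T_jL_2T_{-j}$ has trace $2-4(z-j)^2$, and their commutator has trace
$2+16(z-j)^4$. Taking $j=1$, we see that $\Gamma_z$ contains an elliptic
element for $z\in(0,1)\cup(1,2)$. By J\o rgensen's inequality \cite{Jor},
$\Gamma_z$ is indiscrete for $0<|z-j|<1/2$. So let $\Delta$ be the open
triangle with vertices $0,2,v$, minus the closed disks of radius $1/4$
about $0$, $1$ and $2$.
\end{proof}

\section{Self-bumping}\label{bumping}

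We need a classical consequence of J\o rgensen's inequality. Suppose that
triples generating Kleinian groups $\Gamma_n$ converge to a triple
generating a group $\Gamma$ that contains $T_2$ and $L_2$. Then $\Gamma$
is Kleinian. To see this, fix two words that give loxodromics in $\Gamma$
with no common fixed point. By the inequality, there is an open
neighborhood $W$ of the identity such that, for large $n$, every element
of $\Gamma_n\cap W$ commutes with the values of both words in $\Gamma_n$.
Such an element is trivial. Hence a word whose value in $\Gamma$ lies in
$W$ is trivial in $\Gamma_n$ for all large $n$. This shows that $\Gamma$
is discrete and, since the $\Gamma_n$ have no torsion, torsion free.

\begin{theorem}\label{general}
Suppose that a piece of $N$ has a boundary component of genus at least
two. Then every component $B$ of $MP(G)$ self-bumps at a point where
neither $\overline B$ nor $AH(G)$ is locally connected.
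\end{theorem}

\begin{proof}
The hypothesis says that some piece has negative Euler characteristic.
This depends only on $G$, so we may take $B=B(N)$.

Let $\sigma$ and $\Delta$ be as in Lemma \ref{triangle}. Write
$\sigma(d_1)=T_{2w}$ and $s=t_0d_2$, and put $U=w+\frac12(\Delta-x)$.
Then $U$ is a bounded open neighborhood of $w$, and
$T_{2z}\sigma(s)=T_{x+2(z-w)}L_y$. For $\alpha$ near $T_2$, write
$\alpha=\exp X$ with $X$ traceless and near
$\left(\begin{smallmatrix}0&2\\0&0\end{smallmatrix}\right)$, and set
$\alpha^z=\exp(zX)$. By the fact above and the compactness of $\del U$,
the triple $(\sigma(a),\sigma(b),\sigma(s))$ has an open neighborhood $O$
such that
\begin{equation}\label{wall}
\langle\alpha,\beta,\alpha^z\gamma\rangle\text{ is not Kleinian for }
(\alpha,\beta,\gamma)\in O\text{ and }z\in\del U .
\end{equation}
Shrink $O$ so that the eigenvalues $\pm\mu$ of $X$ satisfy $|\mu|<1$. Let
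$K$ be a compact neighborhood of $\sigma$ among homomorphisms, all of
whose members send $(a,b,s)$ into $O$.

Now fill $\sigma$ with $\bn=(n,m,\dots,m)$. Fix $m$ so large that, for
all $n\ge m$, we have $\sigma_\bn\in K$, $w_{1,\bn}\in U$, and
$|n+z|>\pi$ on $\overline U$. All these fillings identify $s$ with the
same element $g=t_0b^{-m}$ of $G$. Pass to a subsequence converging in
$K$. The restrictions $\rho_n=\sigma_\bn|_G\in B$ then converge to some
$\rho\in\overline B$. Let $V_0$ be the set of points of $AH(G)$ that have
a representative sending $(a,b,g)$ into $O$. It is an open neighborhood
of $\rho$.

Put $\psi_n(z)=4\cos^2(\pi/(n+z))$. We claim that
$\tr^2\eta(a)\notin\psi_n(\del U)$ for $\eta\in V_0$. Otherwise
$\alpha=\eta(a)$ has $\mu=\pm\pi i/(n+z)$ for some $z\in\del U$. Then
$\alpha^{n+z}$ is trivial in $PSL_2(\C)$, so $\alpha^z=\eta(a)^{-n}$. The
group in (\ref{wall}) is then a subgroup of the Kleinian group $\eta(G)$,
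a contradiction.

By the open mapping theorem, $\psi_n(U)$ is open and its boundary lies in
$\psi_n(\del U)$. So
$$Z_n=\{\eta\in V_0:\tr^2\eta(a)\in\psi_n(U)\}$$
is open and closed in $V_0$. It contains $\rho_n$, because
$\tr^2\rho_n(a)=\psi_n(w_{1,\bn})$. It does not contain $\rho$, because
$\tr^2\rho(a)=4\notin\psi_n(U)$.

Let $V\subset V_0$ be any neighborhood of $\rho$. It contains some
$\rho_n$, and $V-Z_n$ contains all sufficiently late terms of the
sequence. Hence $Z_n$ disconnects each of $V\cap B$, $V\cap\overline B$
and $V$.
\end{proof}

\begin{theorem}\label{main}
Suppose that the compact, orientable, irreducible, atoroidal 3-manifold
$N$ contains an essential, boundary incompressible annulus, and that the
core of this annulus cannot be homotoped into a torus component of
$\del N$. Then every component $B$ of the interior of $AH(\pi_1(N))$
self-bumps at some point of $\overline B$.
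\end{theorem}

\begin{proof}
By Lemma \ref{piece}, Theorem \ref{general} applies.
\end{proof}

\begin{cor}
Under the same hypotheses, $\overline B$ is not a manifold, with or
without boundary.
\end{cor}

\begin{proof}
By Theorem \ref{general}, it is not locally connected.
\end{proof}

Theorem \ref{general} applies whenever $\del N$ is incompressible and not
a union of tori, and in particular to acylindrical manifolds with such
boundary. These have no annulus to wrap around. So the conjecture that
closes the preprint \cite{BH}, that all self-bumping comes from wrapping,
does not hold for general $N$. The failure of local connectivity agrees
with the expectation Bromberg expressed in \cite{BrPT}.

\end{document}
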